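\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\conv}{\operatorname{conv}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Optimal one-sided approximants for convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A multiset $A\subseteq\R^d$ is a {\em one-sided $\e$-approximant} for a finite set $P\subseteq \R^d$ if the fraction of $A$ lying in any convex set is at least the fraction of $P$ lying in that set, minus $\e$. Bukh and Nivasch proved that every $P$ has such an approximant whose size is bounded by a tower-type function of $\e$ and $d$, and they left open the problem of finding the true order of this size. We solve the problem for every $d\ge 3$: in the worst case, the smallest one-sided $\e$-approximant has $\Theta_d(\e^{-d})$ points. In the plane we determine the answer up to a factor of $\log^3(1/\e)$. The upper bound adapts a method of Fox, Gromov, Lafforgue, Naor and Pach, in which homogeneous families of sets are used to transfer an overlap property from a dense structure to a sparse random one. The overlap property that we need may be useful elsewhere: given finitely many sets of average measure $\alpha$ with respect to a finitely supported probability measure on $\R^d$, some point has half-space depth greater than $s$ in at least an $\big(\alpha-O_d(s^{1/d})\big)$-fraction of them.
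\end{abstract}

\tableofcontents

\section{Introduction}

Let $P$ be a finite set of points on the line, and let $A$ consist of about $1/\e$ evenly spaced quantiles of $P$. Then every interval contains the same fraction of $A$ as of $P$, up to an error of $\e$. Thus, as far as convex sets can tell, $P$ may be replaced by a set whose size does not depend on $|P|$.

Nothing of the sort is true in the plane. Let $P$ be the vertex set of a convex polygon with many sides, and let $A$ be any small set. We can cut off almost every second vertex of the polygon without losing a point of $A$. This produces two convex sets which contain the same points of $A$, although one of them contains all of $P$ and the other only about half. Observe, however, that the example only forces $A$ to {\em overestimate} some convex set. It leaves room for a small set that never substantially underestimates.

The weakest statement of this kind goes back to 1992. A {\em weak $\e$-net} for $P\subseteq\R^d$ is a set of points that meets every convex set containing more than $\e|P|$ elements of $P$. Alon, B\'ar\'any, F\"uredi and Kleitman~\cite{ABFK} showed that there is always a weak $\e$-net whose size depends only on $\e$ and $d$, a fact which lies at the heart of the $(p,q)$-theorem of Alon and Kleitman~\cite{AK}. A weak net is only required to notice a large convex set. Bukh and Nivasch~\cite{BN} studied sets that have to give every convex set its full share.

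\begin{definition}\label{def:approx}
Let $P\subseteq\R^d$ be finite and nonempty. A finite nonempty multiset $A\subseteq\R^d$ is a {\em one-sided $\e$-approximant} for $P$ if
$$\frac{|A\cap C|}{|A|}\ge \frac{|P\cap C|}{|P|}-\e\qquad\text{for every convex set } C\subseteq\R^d.$$
Points of $A$ are counted with multiplicity and need not belong to $P$. Let $g_d(\e)$ denote the least integer such that every $P\subseteq \R^d$ has a one-sided $\e$-approximant of at most this size.
\end{definition}

It is far from obvious that such an integer exists.

\begin{theorem}[\cite{BN}]\label{thm:BN}
The quantity $g_d(\e)$ is finite for every $d\in\mathbb N$ and $\e>0$.
\end{theorem}

The proof in~\cite{BN} combines a regularity lemma for semi-algebraic hypergraphs with a geometric Ramsey theorem. It bounds $g_d(\e)$ by a tower of exponentials in a power of $1/\e$, whose height grows with $d$. Bukh and Nivasch did not expect this to be close to the truth, but we know of no subsequent improvement, and of no polynomial bound even for $d=2$. In the other direction, every one-sided $\e$-approximant is a weak $\e$-net, so the construction of Bukh, Matou\v{s}ek and Nivasch~\cite{BMN} gives $g_d(\e)=\Omega(\e^{-1}\log^{d-1}(1/\e))$. What is the order of magnitude of $g_d(\e)$?

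The following two theorems answer this question for all $d\ge3$, and answer it up to a logarithmic factor for $d=2$.

\begin{theorem}\label{thm:upper}
For every $d\ge 2$ there is a constant $a_d$ such that for all $0<\e\le\frac12$,
$$g_d(\e)\le \begin{cases} a_d\,\e^{-d} &\text{if } d\ge3,\\ a_2\,\e^{-2}\log^3(1/\e) &\text{if } d=2.\end{cases}$$
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $d\ge2$, $0<\e\le\frac1{4d}$ and $n=\lfloor \frac{1}{4d\e}\rfloor$. There is a set of $n^d$ points in $\R^d$ every one-sided $\e$-approximant of which has at least $n^d/2$ distinct points.
\end{theorem}

\begin{corollary}\label{cor:main}
For every fixed $d\ge3$ we have $g_d(\e)=\Theta(\e^{-d})$.
\end{corollary}

Rubin~\cite{Ru1,Ru2} constructed, for each $d\ge2$, weak $\e$-nets whose size is a power of $1/\e$ with exponent strictly smaller than $d$. Hence Theorem~\ref{thm:lower} also shows that one-sided approximants are polynomially larger than weak nets in every dimension $d\ge 2$.

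\medskip

Our approach to Theorem~\ref{thm:upper} comes from the work of Fox, Gromov, Lafforgue, Naor and Pach~\cite{FGLNP} on geometric expanders. They showed that sparse random hypergraphs inherit the overlap properties of complete ones. Their key tool is a partition of space into boundedly many parts, almost all $(d+1)$-tuples of which are {\em homogeneous} with respect to a given point $q$: either all simplices with one vertex in each of the $d+1$ parts contain $q$, or none does. This turns a geometric condition into a bounded number of combinatorial ones, which a random object can be expected to satisfy. We use homogeneous tuples for the same purpose. If $q$ is surrounded by such a tuple, then every convex set that avoids $q$ must avoid one of the $d+1$ parts altogether. So a single sample point outside a convex set, together with a bounded number of bits, certifies that the set misses a piece of definite measure.

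The example of a convex polygon shows that the sample cannot be taken from $P$ itself. The mass of $P$ first has to be pushed inward, to points that can be surrounded. Let $m$ be a finitely supported measure on $\R^d$. For $R\subseteq\R^d$ and $s\ge0$, write
$$K_s(m,R)=\big\{q\in\R^d:\ m(R\cap H)>s\text{ for every closed half-space } H\ni q\big\}.$$
These are the points of {\em depth} greater than $s$ in $R$. The next result says that all sets $R$ can be served by one and the same inward push.

\begin{theorem}\label{thm:deep}
Let $d\ge2$, let $m$ be a finitely supported measure on $\R^d$ of total mass $M>0$, and let $k$ be a positive integer. There is a finitely supported measure $m'$ of total mass $M$ such that for every $R\subseteq\R^d$ and every $s\ge0$,
\begin{equation}\label{eq:deep}
m'\big(K_s(m,R)\big)\ge m(R)-\frac{dM}{k}-2d(d+1)sk^{d-1}.
\end{equation}
\end{theorem}

Taking $M=1$ and $k=\lceil s^{-1/d}\rceil$ for $0<s\le 1$, and averaging over $m'$, we obtain the overlap statement in the abstract. The exponent $d$ in Theorem~\ref{thm:upper} comes from this relation between the depth $s$ and the error $s^{1/d}$.

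\medskip

We begin in Section~\ref{sec:lower} with the short proof of Theorem~\ref{thm:lower}. Section~\ref{sec:deep} is devoted to Theorem~\ref{thm:deep}. In Section~\ref{sec:homog} we extract from~\cite{FGLNP} the statement about homogeneous sets that we need, and in Section~\ref{sec:upper} we combine these ingredients to prove Theorem~\ref{thm:upper}. Some extensions and open questions are collected in Section~\ref{sec:remarks}.

We write $[n]=\{1,\ldots,n\}$, and constants implied by the $O(\cdot)$ notation depend on $d$ only. No general position assumption is made. We freely use the theorems of Helly and Carath\'eodory, and the centerpoint theorem: for a finitely supported measure of mass $M$ on $\R^d$, there is a point such that all closed half-spaces containing it have mass at least $M/(d+1)$. See~\cite{Ma} for these facts.

\section{A lower bound from the stretched grid---Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

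We use a variant of the stretched grid of~\cite{BMN}. As in Schmidt's lower bound for the discrepancy of convex sets~\cite{Sch}, the boundary of the test set will be adjusted to the approximant one small piece at a time.

For $x\in[n]^d$, put $|x|=x_1+\cdots+x_d$ and $p(x)=\big((d+1)^{x_1},\ldots,(d+1)^{x_d}\big)$, and let $P=p([n]^d)$. Define a rounding map $\varphi:\R^d\to[n]^d$ by letting $\varphi(a)_i$ be the least $t\in[n]$ with $a_i\le(d+1)^t$, or $n$ if there is no such $t$. Call $X\subseteq[n]^d$ an {\em up-set} if it is closed upward in the coordinatewise order.

\begin{claim}\label{cl:upset}
If $X$ is an up-set and $a\in\conv p(X)$, then $\varphi(a)\in X$.
\end{claim}

\begin{proof}
Write $y=\varphi(a)$. Since $a\in\conv P$, we have $a_i\le(d+1)^{y_i}$ for all $i$. Hence $a$ lies in the half-space $\{z:\ \sum_i (d+1)^{-y_i}z_i\le d\}$, and so does $p(x)$ for some $x\in X$. If $x_i>y_i$ for some $i$, then the $i$th term alone is at least $d+1$, while the other terms are positive. Therefore $x\le y$, and $y\in X$.
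\end{proof}

Let $A$ be a one-sided $\e$-approximant for $P$. Let $x$ be uniformly distributed in $[n]^d$, and let $y=\varphi(a)$, where $a$ is a uniformly random element of $A$. The half-spaces $\{z:\ z_i\le(d+1)^t\}$ show that $\Pr[y_i>t]\le\Pr[x_i>t]+\e$ for $1\le t<n$. Summing over $t$ and $i$, we get
\begin{equation}\label{eq:low1}
\E|y|\le\E|x|+d\e n.
\end{equation}
On the other hand, for each integer $\ell$ with $d\le\ell\le dn$, the set
$$X_\ell=\{z\in[n]^d:\ |z|>\ell\}\cup\{z\in[n]^d\setminus\varphi(A):\ |z|=\ell\}$$
is an up-set. Applying Definition~\ref{def:approx} and Claim~\ref{cl:upset} to $\conv p(X_\ell)$, we find that
$$\Pr\big[|y|>\ell\big]=\Pr[y\in X_\ell]\ge\Pr\big[|x|>\ell\big]+\Pr\big[|x|=\ell,\ x\notin\varphi(A)\big]-\e.$$
The sum of these inequalities over $\ell$ gives
\begin{equation}\label{eq:low2}
\E|y|\ge\E|x|+\Pr[x\notin\varphi(A)]-d\e n.
\end{equation}
By~\eqref{eq:low1} and~\eqref{eq:low2}, $\Pr[x\notin\varphi(A)]\le2d\e n\le\frac12$. Thus $\varphi(A)$ has at least $n^d/2$ elements, as required.\qed

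\section{Deep overlap---Proof of Theorem~\ref{thm:deep}}\label{sec:deep}

As in~\cite{AK}, linear programming duality reduces the task to finding a single point that lies in many sets. We find this point as a lexicographic minimum, in the manner of the standard proof of the fractional Helly theorem~\cite[Chapter 8]{Ma}, and analyze it by the leave-one-out argument of G\"artner and Welzl~\cite{GW}. The additional difficulty is that the point has to be deep.

Rescaling $m$ and $s$, we may assume that $M=1$. Let $W$ be the support of $m$ and $Q=\conv W$. Each $K_s(m,R)$ is a subset of $Q$. It is convex, since a half-space that meets a segment contains one of its endpoints. It is closed, since a closed half-space can be slightly enlarged without acquiring new points of $W$.

A {\em test} is a pair $(R,s)$ in which $R\subseteq W$ and $s$ is the mass of some subset of $W$. There are finitely many tests. It suffices to prove~\eqref{eq:deep} for them, because decreasing $s$ to the nearest such mass does not change $K_s(m,R)$.

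Consider a finite sequence $\mathbf t$ of tests $(R_i,s_i)$, and write $K_i=K_{s_i}(m,R_i)$. For a nonempty set $T$ of at most $d$ indices, put $R_T=\bigcap_{i\in T}R_i$ and $s_T=\max_{i\in T}s_i$. We say that $x\in R_T$ is {\em extreme for $T$} if at least one of the two sets
\begin{equation}\label{eq:halves}
\{z\in R_T:\ z_d\le x_d\},\qquad\{z\in R_T:\ z_d\ge x_d\}
\end{equation}
has mass at most $(d+1)s_T$. Among the points for which the first set is this light, consider one with the largest last coordinate, and argue symmetrically for the second set. This shows that
\begin{equation}\label{eq:extreme}
m\big(\{x:\ x\text{ is extreme for }T\}\big)\le2(d+1)s_T.
\end{equation}
For $x\in W$, let $I(x)=\{i:\ x\in R_i\}$, let $B(x)$ be the union of all sets $T$ for which $x$ is extreme, and let $G(x)=I(x)\setminus B(x)$. Denote by $\Pi_x$ the hyperplane $\{z:\ z_d=x_d\}$.

\begin{lemma}\label{lem:helly}
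For every $x\in W$, the compact set $Q\cap\Pi_x\cap\bigcap_{i\in G(x)}K_i$ is nonempty.
\end{lemma}

\begin{proof}
If $G(x)$ is empty, the set contains $x$. Otherwise, take any nonempty $T\subseteq G(x)$ with $|T|\le d$. As $x$ is not extreme for $T$, both sets in~\eqref{eq:halves} have mass greater than $(d+1)s_T$. Their centerpoints therefore belong to $\bigcap_{i\in T}K_i$, and they lie in the two opposite closed half-spaces bounded by $\Pi_x$. By convexity, $\bigcap_{i\in T}K_i$ meets $\Pi_x$. Since $\Pi_x$ has dimension $d-1$ and $K_i\subseteq Q$, the lemma follows from Helly's theorem in $\Pi_x$.
\end{proof}

Let $q(x,\mathbf t)$ be the lexicographically smallest point of the set in Lemma~\ref{lem:helly}. It does not depend on the order of the tests. Write $\mathbf t^{-i}$ for the sequence $\mathbf t$ with its $i$th term omitted.

\begin{lemma}\label{lem:stable}
For all but at most $d$ indices $i\in G(x)$, we have $q(x,\mathbf t^{-i})\in K_i$.
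\end{lemma}

\begin{proof}
Let $F$ be the convex set of points of $Q\cap\Pi_x$ that precede $q(x,\mathbf t)$ lexicographically. Then $F\cap\bigcap_{i\in G(x)}K_i=\emptyset$. By Helly's theorem in $\Pi_x$, there is $G_0\subseteq G(x)$ with $|G_0|\le d$ and $F\cap\bigcap_{i\in G_0}K_i=\emptyset$. Let $i\in G(x)\setminus G_0$. The index $i$ belongs to no set for which $x$ is extreme. Hence omitting the $i$th test leaves $B(x)$ unchanged, and replaces $G(x)$ by $G(x)\setminus\{i\}\supseteq G_0$. It follows that $q(x,\mathbf t^{-i})=q(x,\mathbf t)\in K_i$.
\end{proof}

Now let $\pi$ be any probability distribution on tests. Let $\mathbf t$ consist of $k$ independent tests drawn from $\pi$, and independently draw $x$ from $m$. Each index lies in at most $k^{d-1}$ of the sets $T$, so~\eqref{eq:extreme} yields
$$\E|B(x)|\le 2d(d+1)\,\E\sum_Ts_T\le2d(d+1)k^{d}\,\E_\pi s.$$
Also, $\E|I(x)|=k\,\E_\pi m(R)$. By symmetry and Lemma~\ref{lem:stable},
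$$\Pr\big[q(x,\mathbf t^{-k})\in K_k\big]\ge\frac{\E|I(x)|-\E|B(x)|-d}{k}\ge\E_\pi\Big[m(R)-\frac dk-2d(d+1)sk^{d-1}\Big].$$
The point $q(x,\mathbf t^{-k})$ is independent of the $k$th test, and it takes its values in a finite set $Q_0$ that does not depend on $\pi$. So for every $\pi$ there is $q\in Q_0$ with
$$\E_\pi\Big[\mathbf 1_{\{q\in K_s(m,R)\}}-m(R)+\frac dk+2d(d+1)sk^{d-1}\Big]\ge0.$$
By the minimax theorem, there is a probability measure $m'$ on $Q_0$ for which the $m'$-average of the expression in brackets is nonnegative for every test. This is~\eqref{eq:deep}.\qed

\section{Homogeneous sets around a deep point}\label{sec:homog}

The partition theorem mentioned in the introduction reads as follows.

\begin{theorem}[{\cite[Theorem 1.8]{FGLNP}}]\label{thm:partition}
Let $d\in\mathbb N$ and $\zeta>0$, and let $r$ be sufficiently large in terms of $d$ and $\zeta$. Given a point $q\in\R^d$ and a finite Borel measure on $\R^d$ that vanishes on hyperplanes, one can divide $\R^d$ into $r$ measurable parts of the same measure so that the proportion of $(d+1)$-tuples of parts that fail to be homogeneous with respect to $q$ is at most $\zeta$.
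\end{theorem}

We need to surround $q$ by sets whose mass is proportional to the depth of $q$, however small that depth may be. Results of this type were obtained by Fabila-Monroy and Huemer~\cite{FH} and by Schnider~\cite{Sc}. We include a proof that allows weights and degenerate positions.

\begin{lemma}\label{lem:surround}
For every $d$ there is $\gamma=\gamma(d)>0$ with the following property. Let $m$ be a finitely supported measure on $\R^d$, let $s>0$, and suppose that every closed half-space containing $q$ has mass at least $s$. Then there are subsets $Y_1,\ldots,Y_{d+1}$ of the support of $m$, each of mass at least $\gamma s$, such that every convex set that meets all of them contains $q$.
\end{lemma}

\begin{proof}
We first build a measure $m^*\le m$ as a sum of measures, each of which puts some weight $u$ on every point of a set $T$ with $|T|\le d+1$ and $q\in\conv T$. We continue until the weights $u$ add up to $s/(d+1)$. Before that moment the mass used is less than $s$, so $q$ lies in the convex hull of the support of $m-m^*$, and Carath\'eodory's theorem supplies the next set $T$. If we always take $u$ as large as possible, every step but the last exhausts a point, so the process ends. The total mass of $m^*$ is at most $s$, and every closed half-space containing $q$ has $m^*$-mass at least $s/(d+1)$.

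For $\rho>0$, spread each atom of $m^*$ uniformly over the ball of radius $\rho$ around it, and normalize to get a probability measure $m_\rho$. Every closed half-space containing $q$ has $m_\rho$-measure at least $1/(2d+2)$. By the $\e$-net theorem~\cite{HW}, there is $n=n(d)\ge d+1$ such that, with probability at least $\frac12$, a sample of $n$ independent points from $m_\rho$ meets all these half-spaces, and therefore has $q$ in its convex hull. By Carath\'eodory's theorem, the simplex spanned by $d+1$ independent points contains $q$ with probability at least $p=\frac12\binom n{d+1}^{-1}$.

Apply Theorem~\ref{thm:partition} to $m_\rho$ with $\zeta=p/3$, choosing $r=r(d)$ so large that $d+1$ independent points fall into distinct parts with probability at least $1-p/3$. As $2p/3<p$, there are $d+1$ parts such that all simplices with one vertex in each of them contain $q$. Let $Y_i$ be the set of atoms of $m^*$ whose balls meet the $i$th of these parts. Then $m(Y_i)\ge m^*(Y_i)\ge s/((d+1)r)$.

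There are finitely many possibilities for $(Y_1,\ldots,Y_{d+1})$, so one of them occurs for a sequence of radii $\rho\to0$. For this choice, any points $y_i\in Y_i$ are limits of points whose convex hull contains $q$. Hence $q\in\conv\{y_1,\ldots,y_{d+1}\}$.
\end{proof}

\section{Small approximants by random sampling---Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

Here is an outline. Using Theorem~\ref{thm:deep}, we replace the uniform measure $\mu$ on $P$ by a measure $\nu$, from which the approximant is sampled. Using Lemma~\ref{lem:surround}, we encode each convex set by the pieces that it misses, listed from large to small. A set that misses many small pieces has a long code, which is expensive in the union bound. But such a set also receives more than its share of $\nu$, and this surplus pays for the code. The encoding by a few sample points follows the fingerprint method of Kleitman and Winston~\cite{KW} (see also~\cite{BMS,ST}), and the separate treatment of the scales is a form of chaining~\cite{Du}.

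Fix an integer $k$ that is large in terms of $d$. Put $J=\lceil d\log_2k\rceil$, and let
$$\beta=\begin{cases}2/5&\text{if }d\ge3,\\1/2&\text{if }d=2,\end{cases}\qquad s_j=2^jk^{-d},\qquad w_j=w2^{-\beta j}\qquad(0\le j\le J),$$
where $w$ is determined by $\sum_{j=0}^Jw_j=1$. Note that $\frac15\le w\le1$ and $s_J\ge1$. The error of our approximant will be proportional to
$$\eta=\frac1k\sum_{j=0}^Jw_j2^{j/d}\ge\frac1k.$$
For $d\ge3$ we have $\beta>1/d$, so $\eta=O(1/k)$. For $d=2$ we have $\eta=w(J+1)/k=\Theta(k^{-1}\log k)$.

\subsection{The measure to be sampled}
We need $\nu$ to dominate a mixture of $\mu$ and $\nu$ itself, at all the depths $s_j$.

\begin{proposition}\label{prop:measure}
There is a finitely supported measure $\nu$, of total mass between $1-\frac1k$ and $1$, with the following properties. Let $\lambda=\frac12(\mu+\nu)$, let $V$ be the support of $\lambda$, and write $K_j(R)=V\cap K_{s_j}(\lambda,R)$. Then, for a constant $a=a(d)>0$,
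\begin{enumerate}
\item[(a)] $\nu\big(\bigcup_{j=0}^JK_j(R_j)\big)\ge\sum_{j=0}^Jw_j\lambda(R_j)-a\eta$ for all $R_0,\ldots,R_J\subseteq V$;
\item[(b)] $\nu(K_l(R))\ge\lambda(R)-a2^l\eta$ for all $R\subseteq V$ and $0\le l\le J$.
\end{enumerate}
\end{proposition}

\begin{proof}
Theorem~\ref{thm:deep} remains true for any real parameter $\kappa>0$ in place of $k$, with an error of $O(M/\kappa+s\kappa^{d-1})$. Indeed, for $\kappa\ge1$ we can use $\lceil\kappa\rceil$, and for $\kappa<1$ there is nothing to prove.

Set $m_0=\mu/2$. Suppose that $i<J$ and that $m_i$ has been defined and has mass $2^{-i-1}$. For $0\le j\le J$, let $m_{i,j}$ be the measure obtained from $m_i$ with the parameter $\kappa=k2^{-i/2-j/d}$, and put $m_{i+1}=\frac12\sum_jw_jm_{i,j}$. Finally, let
$$\nu_j=\sum_{i=0}^{J-1}m_{i,j},\qquad\nu=\sum_{j=0}^Jw_j\nu_j=2(m_1+\cdots+m_J).$$
Then $\nu$ has mass $1-2^{-J}$, and $\lambda=m_0+\cdots+m_J$. In particular $m_i\le\lambda$, so $K_s(m_i,R)\subseteq K_s(\lambda,R)$. Using $d\ge2$, we obtain
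$$m_{i,j}(K_l(R))\ge m_i(R)-O\Big(\frac{2^{-i/2}\,2^{j/d}\,(1+2^{l-j})}{k}\Big).$$
Sum this over $i<J$. Since $m_J$ has mass less than $1/k$, we get
$$\nu_j(K_l(R))\ge\lambda(R)-O\Big(\frac{2^{j/d}(1+2^{l-j})}k\Big).$$
Multiplying by $w_j$ and summing over $j$ gives (b). Doing the same with $l=j$ and $R=R_j$ gives (a).
\end{proof}

\subsection{Encoding a convex set}\label{sec:encode}
Fix a linear order on $V$. For every $j$, every $R\subseteq V$ and every $q\in K_j(R)$, fix once and for all sets $Y_1,\ldots,Y_{d+1}\subseteq R$ as in Lemma~\ref{lem:surround}, applied to the restriction of $\lambda$ to $R$ with $s=s_j$.

Let $A\subseteq V$, and let $C$ be a convex set. We describe a procedure that gradually shrinks a set $R$, starting from $R=V$ and maintaining $C\cap V\subseteq R$. If $q\in K_j(R)\setminus C$, then $C$ is disjoint from one of the sets $Y_i$ belonging to $(j,R,q)$. To {\em cut at $q$} is to take the least such $i$, write down the letter $i$, and replace $R$ by $R\setminus(Y_i\cup\{q\})$.

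The procedure has rounds $j=J-1,J-2,\ldots,0$. In round $j$, we repeatedly carry out the first of the following instructions that applies.
\begin{enumerate}
\item If $K_j(R)\setminus R$ is nonempty, cut at its first point.
\item If $K_j(R)\cap(A\setminus C)$ is nonempty, {\em mark} its first point and cut at that point.
\item End the round.
\end{enumerate}
Instruction (1) is legitimate because $V\setminus R$ is disjoint from $C$. Each cut in round $j$ decreases $\lambda(R)$ by at least $\gamma s_j$, so the round terminates.

Let $R_J=V$, and let $R_j$ be the value of $R$ at the end of round $j$. Let $S_j$ be the set of points marked in this round, and let $\omega_j\in[d+1]^{n_j}$ be the word written during it, so that $n_j$ is the number of cuts. Define
$$D_j=R_{j+1}\setminus R_j,\qquad Z_j=R_{j+1}\setminus K_{j+1}(R_{j+1}),\qquad U=\bigcup_{j=0}^JK_j(R_j).$$

\begin{lemma}\label{lem:encode}
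The procedure has the following properties.
\begin{enumerate}
\item[(a)] $K_j(R_j)\subseteq R_j$ for $0\le j\le J$, and $A\cap U\subseteq C\cap V\subseteq R_0$.
\item[(b)] The sets $S_j$ are pairwise disjoint, and $S_j\subseteq A\cap Z_j$.
\item[(c)] $|S_j|\le n_j\le\lambda(D_j)/(\gamma s_j)$.
\item[(d)] $R_j$ is determined by $R_{j+1}$, $S_j$ and $\omega_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
When round $j$ ends, $K_j(R_j)\subseteq R_j$ and $A\cap K_j(R_j)\subseteq C$. The same holds for $j=J$, since $s_J\ge1$ implies $K_J(V)=\emptyset$. This proves (a).

A point is marked only when instruction (1) does not apply. It therefore belongs to $R$ at that moment, and is then deleted from $R$, so it is never marked again. A point marked in round $j$ lies in $A\setminus C$, and hence not in $K_{j+1}(R_{j+1})$. This proves (b), and (c) is clear.

For (d), rerun the round with $S_j$ in place of $A\setminus C$, reading the letters from $\omega_j$. Since $S_j$ is a subset of $A\setminus C$ that contains every point selected by instruction (2), the same steps are taken.
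\end{proof}

A sequence $\tau=(S_i,\omega_i)_{j\le i<J}$ that arises from some pair $(A,C)$ will be called a {\em $j$-history}. We write $S(\tau)=\bigcup_{i\ge j}S_i$. By Lemma~\ref{lem:encode}(d), a $j$-history determines $R_i$, $D_i$ and $Z_i$ for $j\le i<J$, as well as $Z_{j-1}$ if $j\ge1$. A $0$-history also determines $U$.

\subsection{The random sample}
Let $\delta\in(0,1)$ be a constant to be chosen at the end. Until then, the implied constants do not depend on $\delta$. For $0\le j<J$, put
$$\sigma_j=\delta8^{-j},\qquad b_j=\ln\frac{e(d+1)}{\sigma_j},\qquad\theta_j=\frac{w_{j+1}}2,$$
and let
\begin{equation}\label{eq:N}
N=\frac{k^d}{\delta}\max_{0\le j<J}b_j2^{(2\beta-1)j}\ge k^d,\qquad t=\ln\big(4(J+2)\big).
\end{equation}
We define the {\em cost} of round $j$, and the cost of a $j$-history, to be
$$\ell_j=b_jn_j+\sigma_jN\nu(Z_j)+1\qquad\text{and}\qquad L_j=\ell_j+\ell_{j+1}+\cdots+\ell_{J-1}.$$

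\begin{lemma}\label{lem:kraft}
For every $0\le j<J$,
$$\sum_{\tau}e^{-L_j(\tau)}\prod_{x\in S(\tau)}\big(eN\nu(x)\big)\le1,$$
where the sum is over all $j$-histories.
\end{lemma}

\begin{proof}
Fix the records of the rounds that precede round $j$, and with them the set $Z_j$. We have $(d+1)e^{-b_j}=\sigma_j/e\le\frac12$. By Lemma~\ref{lem:encode}(b) and (c), the sum of $e^{-\ell_j}\prod_{x\in S_j}(eN\nu(x))$ over the possible pairs $(S_j,\omega_j)$ is at most
$$e^{-\sigma_jN\nu(Z_j)-1}\sum_{S\subseteq Z_j}\ \prod_{x\in S}\big(eN\nu(x)\big)\sum_{n\ge|S|}\Big(\frac{\sigma_j}e\Big)^n\le\frac2e\,e^{-\sigma_jN\nu(Z_j)}\prod_{x\in Z_j}\big(1+\sigma_jN\nu(x)\big)\le1.$$
As the sets $S_i$ are disjoint, the lemma follows by downward induction on $j$.
\end{proof}

Let $\xi_x$, for $x\in V$, be independent Poisson random variables with means $N\nu(x)$. Write $\xi(D)=\sum_{x\in D\cap V}\xi_x$. From now on, the procedure of Section~\ref{sec:encode} is run with $A=\{x:\ \xi_x\ge1\}$.

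\begin{lemma}\label{lem:sample}
With probability at least $\frac12$, we have $|\xi(V)-N\nu(V)|\le2\sqrt N$, and for every convex set $C$,
\begin{align}
\xi(D_j)&\le(1+\theta_j)N\nu(D_j)+(L_j+t)/\theta_j\qquad(0\le j<J),\label{eq:s1}\\
\xi(R_0\setminus U)&\le\tfrac32N\nu(R_0\setminus U)+2(L_0+t),\label{eq:s2}\\
N\nu(U\setminus R_0)&\le L_0+t.\label{eq:s3}
\end{align}
\end{lemma}

\begin{proof}
By Chebyshev's inequality, the first assertion fails with probability at most $\frac14$.

Fix $S,D\subseteq V$ and $0<\theta\le1$. The indicator of the event $S\subseteq A$ is at most $\prod_{x\in S}\xi_x$. A Poisson variable $\xi$ with mean $u$ satisfies $\E e^{\theta\xi}=e^{u(e^\theta-1)}$ and $\E[\xi e^{\theta\xi}]=ue^\theta\,\E e^{\theta\xi}$. Since $e^\theta-1\le\theta+\theta^2$, it follows that
$$\E\big[\mathbf 1_{\{S\subseteq A\}}e^{\theta\xi(D)}\big]\le e^{(\theta+\theta^2)N\nu(D)}\prod_{x\in S}\big(eN\nu(x)\big).$$
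By Markov's inequality, for every $L\ge0$,
\begin{equation}\label{eq:tail}
\Pr\Big[S\subseteq A\ \text{ and }\ \xi(D)>(1+\theta)N\nu(D)+\frac{L+t}\theta\Big]\le e^{-L-t}\prod_{x\in S}\big(eN\nu(x)\big).
\end{equation}
If~\eqref{eq:s1} fails for some $C$, then the event in~\eqref{eq:tail} occurs for some $j$-history $\tau$, with $S=S(\tau)$, $D=D_j(\tau)$, $L=L_j(\tau)$ and $\theta=\theta_j$. By Lemma~\ref{lem:kraft}, this has probability at most $e^{-t}$ for each $j$. The same argument, with $0$-histories and $\theta=\frac12$, applies to~\eqref{eq:s2}.

By Lemma~\ref{lem:encode}(a), the set $F=U\setminus R_0$ is always disjoint from $A$. For a fixed $0$-history $\tau$, the probability that $S(\tau)\subseteq A$ and $F(\tau)\cap A=\emptyset$ is at most $e^{-N\nu(F(\tau))}\prod_{x\in S(\tau)}N\nu(x)$: it is zero if $S(\tau)$ meets $F(\tau)$, and otherwise the two events are independent. Summing over the histories that violate~\eqref{eq:s3} and using Lemma~\ref{lem:kraft}, we again get at most $e^{-t}$. Finally, $(J+2)e^{-t}=\frac14$.
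\end{proof}

\subsection{The surplus pays for the cost}
Fix an outcome $\xi$ as in Lemma~\ref{lem:sample}, and a convex set $C$. Put
$$u_j=\lambda(R_j\setminus R_0),\qquad\Gamma=\sum_{j=0}^Jw_ju_j,\qquad X=\frac{\nu(R_0)-\mu(R_0)}2+\nu(U\setminus R_0)+a\eta.$$
Up to small terms, $2X$ is the surplus of $\nu$ over $\mu$ on $R_0$. Proposition~\ref{prop:measure}(a) states that $\nu(U)\ge\lambda(R_0)+\Gamma-a\eta$. Substituting $\nu(U)=\nu(R_0)-\nu(R_0\setminus U)+\nu(U\setminus R_0)$, we obtain
\begin{equation}\label{eq:surplus}
\Gamma+\nu(R_0\setminus U)\le X.
\end{equation}
In particular, $X\ge0$. We also record that $\frac12\nu(D_j)\le\lambda(D_j)\le u_{j+1}$. Next we bound the total contribution of the costs,
$$E=\frac1N\sum_{j=0}^{J-1}\frac{L_j+t}{\theta_j}.$$

\begin{lemma}\label{lem:cost}
$E=O(\delta X+\eta)$.
\end{lemma}

\begin{proof}
We have $\sum_{i\le j}1/\theta_i=O(2^{\beta j})$. Hence, changing the order of summation,
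$$E=O\bigg(\sum_{j=0}^{J-1}2^{\beta j}\Big(\frac{b_jn_j}N+\sigma_j\nu(Z_j)+\frac{1+t}N\Big)\bigg).$$
We treat the three terms in turn. By Lemma~\ref{lem:encode}(c) and~\eqref{eq:N},
$$2^{\beta j}\,\frac{b_jn_j}N\le\frac{2^{(\beta-1)j}b_jk^d}{\gamma N}\,u_{j+1}\le\frac\delta\gamma\,2^{-\beta j}u_{j+1}=O(\delta w_{j+1}u_{j+1}).$$
By~\eqref{eq:surplus}, these terms add up to $O(\delta X)$.

Since $K_{j+1}(R_{j+1})\subseteq R_{j+1}$, Proposition~\ref{prop:measure}(b) gives
$$\nu(Z_j)\le\nu(R_{j+1})-\lambda(R_{j+1})+a2^{j+1}\eta=\frac{\nu(R_{j+1})-\mu(R_{j+1})}2+a2^{j+1}\eta\le X+u_{j+1}+a2^{j+1}\eta.$$
As $2^{\beta j}\sigma_j\le\delta4^{-j}$ and $4^{-j}=O(w_{j+1})$, the second terms add up to $O(\delta X+\delta\Gamma+\eta)=O(\delta X+\eta)$.

The third terms add up to $O(t2^{\beta J}/N)=O(k^{d(\beta-1)}\log k)$. This is $O(k^{-1}\log k)$ if $d=2$ and $O(1/k)$ if $d\ge3$, so in both cases it is $O(\eta)$.
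\end{proof}

We can now estimate $\xi(C)$. By Lemma~\ref{lem:encode}(a),
$$\xi(C)\ge\xi(U)\ge\xi(V)-\sum_{j=0}^{J-1}\xi(D_j)-\xi(R_0\setminus U).$$
Note that $\nu(V)-\sum_j\nu(D_j)=\nu(R_0)$, that $\sum_j\theta_j\nu(D_j)\le\Gamma$, and that $(L_0+t)/N\le E/2$. Therefore~\eqref{eq:s1}, \eqref{eq:s2} and~\eqref{eq:surplus} imply
$$\frac{\xi(C)}N\ge\nu(R_0)-\Gamma-\frac32\nu(R_0\setminus U)-2E-\frac2{\sqrt N}\ge\nu(R_0)-\frac32X-2E-\frac2{\sqrt N}.$$
By the definition of $X$, by~\eqref{eq:s3}, and because $C\cap V\subseteq R_0$,
$$\nu(R_0)=\mu(R_0)+2X-2\nu(U\setminus R_0)-2a\eta\ge\mu(C)+2X-E-2a\eta.$$
Since $N^{-1/2}\le1/k\le\eta$, the last two inequalities combine to give
$$\frac{\xi(C)}N\ge\mu(C)+\frac X2-3E-O(\eta).$$
By Lemma~\ref{lem:cost}, we can choose $\delta=\delta(d)$ so small that $3E\le X/2+O(\eta)$. With this choice, $\xi(C)/N\ge\mu(C)-O(\eta)$ for every convex set $C$.

Consider the multiset in which each $x\in V$ appears $\xi_x$ times. Its size satisfies $0<\xi(V)\le N+2\sqrt N=(1+O(\eta))N$, so it is a one-sided $O(\eta)$-approximant for $P$. Now that $\delta$ is fixed, $b_j=O(j+1)$. If $d\ge3$, then $2\beta-1<0$, so $N=O(k^d)$, and it suffices to take $k=O(1/\e)$. If $d=2$, then $N=O(k^2\log k)$, and it suffices to take $k=O(\e^{-1}\log(1/\e))$. Theorem~\ref{thm:upper} follows.\qed

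\section{Concluding remarks}\label{sec:remarks}

The proof of Theorem~\ref{thm:upper} applies verbatim to any finitely supported probability measure $\mu$. The proof of Theorem~\ref{thm:lower} applies verbatim if the points of the approximant may carry arbitrary nonnegative weights. Thus Corollary~\ref{cor:main} is unaffected by allowing weights on either side.

Call a function $f:\R^d\to[0,1]$ {\em quasi-concave} if all the sets $\{f>u\}$ are convex. Integrating the inequality in Definition~\ref{def:approx} over $u$, we see that a one-sided $\e$-approximant $A$ for $P$ satisfies
$$\frac1{|A|}\sum_{x\in A}f(x)\ge\frac1{|P|}\sum_{x\in P}f(x)-\e$$
for all such functions simultaneously. So for $d\ge3$, the number of nodes needed for a one-sided quadrature rule for quasi-concave functions is also $\Theta(\e^{-d})$ in the worst case.

In the plane we have not determined the exact order: our results place $g_2(\e)$ between constant multiples of $\e^{-2}$ and $\e^{-2}\log^3(1/\e)$. The proof needs $\beta>1/d$ in order to sum the errors of the different scales, and $\beta<1/2$ in order to sum their costs. For $d=2$ no $\beta$ meets both requirements. It would be interesting to know whether a more evenly distributed sample removes the logarithms.

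Finally, our argument does not yield an efficient algorithm, since the linear program behind Theorem~\ref{thm:deep} has a constraint for every subset of the support. For fixed $d$, can one-sided approximants of optimal size be computed in time polynomial in $|P|$ and $1/\e$?

\end{document}
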